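\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\D{\mathcal{D}}
\def\cP{\mathcal{P}}
\def\ddb{i\partial\bar\partial}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{K\"ahler metrics on spaces of stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mirror symmetry suggests that the space of Bridgeland stability conditions on
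a triangulated category, taken modulo $\C$ and modulo autoequivalences, should
resemble a moduli space of Calabi--Yau manifolds. In particular, it should be
K\"ahler, and its Hodge line bundle should be positive. We prove both statements
for every triangulated category, assuming only the support property. The
K\"ahler potential is given by a formula in the masses of the lightest
semistable objects. From it we obtain a complete smooth K\"ahler metric and a
canonical real analytic one, both invariant under autoequivalences. We also
show that the Hodge bundle is {\em ample} on compact sets: automorphic forms
separate the points of the quotient and embed it locally. Consequently, every
compact analytic subspace of the quotient is projective.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{se:introduction}

Let $\D$ be an essentially small triangulated category, and let
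$v\colon K(\D)\to\Lambda$ be a surjection onto a lattice of rank $r\geq 2$.
A stability condition $\sigma=(Z,\cP)$ consists of a central charge
$Z=Z_\sigma\in\Hom(\Lambda,\C)$ and a compatible slicing \cite{Br07}.
We extend $Z$ linearly to $\Lambda_\R$ and write $Z(E)$ for $Z(v(E))$.
Let $S_\sigma\subset\Lambda$ be the set of classes of nonzero semistable objects;
it is symmetric and generates $\Lambda$. The {\bf mass} of a semistable object
$E$ is $|Z(E)|$. We always impose the {\bf support property} \cite{KS}, which says that
$$
\|U\|_\sigma=\sup_{\gamma\in S_\sigma}\frac{|U(\gamma)|}{|Z(\gamma)|}<\infty
\quad\forall\ U\in\Hom(\Lambda,\C).
$$
These stability conditions form a complex manifold $\Stab_\Lambda(\D)$, on which
$\sigma\mapsto Z_\sigma$ is a local isomorphism. Fix a connected component $\Sigma$.

A number $t\in\C$ acts on $\Sigma$ by multiplying $Z$ by $e^t$ and adding
$\im t/\pi$ to all phases. The quotient $M=\Sigma/\C$ is a complex manifold, and the
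central charge induces a local isomorphism
$\varpi\colon M\to\PP(\Hom(\Lambda,\C))$. The {\bf Hodge bundle} is
$\lambda=\varpi^*\mathcal O(-1)$. Sections of $\lambda^k$ are the functions on $\Sigma$ of
{\bf weight} $k$, that is, the functions with $f(t\cdot\sigma)=e^{-kt}f(\sigma)$.
A {\bf potential} is a continuous function $u\colon\Sigma\to\R$ such that
$u(t\cdot\sigma)=u(\sigma)-\re t$. It defines the Hermitian metric $|f|e^{-u}$ on
$\lambda$, with curvature the current $2\,\ddb u$ on $M$.
Finally, let $\Aut$ be the group of exact autoequivalences which preserve
$\ker v$ and $\Sigma$, and let $\Gamma$ be its image in the group of automorphisms
of $M$. The word {\bf invariant} refers to these groups.

When $\D$ is the derived category of a Calabi--Yau manifold, the complex moduli space
of the mirror is expected to embed in $\Gamma\backslash M$ \cite[Section 3]{Br09},
with $\lambda$ corresponding to the line of holomorphic volume forms.
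That line bundle is positive, and its curvature is the Weil--Petersson metric.
Bridgeland \cite{Br09} raised the problem of constructing geometric structures on
spaces of stability conditions, and Fan, Kanazawa and Yau \cite{FKY} took up the search
for a Weil--Petersson metric. This paper settles the underlying existence problem:
does $M$ carry an invariant K\"ahler metric, and does $\lambda$ carry an invariant metric
of positive curvature? As far as we know, this was previously understood only in
examples where $M$ can be described. Pulling back the Fubini--Study metric does
not help, since it is rarely invariant and it makes $\lambda$ negative.

\begin{definition}\label{de:potentials}
For $1\leq j\leq r$, let $m_j(\sigma)$ be the least number $m$ such that the classes
$\gamma\in S_\sigma$ with $|Z(\gamma)|\leq m$ span a space of dimension at least $j$.
The {\bf mass potentials} are
\begin{gather*}
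A=\frac12\log\sum_{j=1}^r m_j^{-2},\qquad B=-\frac1r\sum_{j=1}^r\log m_j,\\
C=\frac1r\log\sup_{\gamma_1,\dots,\gamma_r\in S_\sigma}
\frac{|\det(\gamma_1,\dots,\gamma_r)|}{|Z(\gamma_1)|\cdots|Z(\gamma_r)|},
\end{gather*}
where the determinant is taken in a basis of $\Lambda$.
\end{definition}

These functions are invariant by construction. They are well defined because,
by the support property, only finitely many classes in $S_\sigma$ have mass below a
given bound.

\begin{theorem}\label{th:main}
Let $\Sigma$ be a component of $\Stab_\Lambda(\D)$, and let $M=\Sigma/\C$. Then
\begin{itemize}
\item The group $\Gamma$ acts properly discontinuously on $M$.
\item The functions $A$, $B$ and $C$ are plurisubharmonic potentials, and the current
$\ddb A$ is strictly positive on $M$.
\item There exists a smooth invariant potential $\varphi$ such that $\ddb\varphi$ is a
complete K\"ahler metric on $M$.
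\end{itemize}
\end{theorem}

Thus $\Gamma\backslash M$ is a complete K\"ahler orbifold with positive Hodge bundle.
We make no Calabi--Yau, smoothness or properness assumption on $\D$.
The potential $\varphi$ is a smoothing of an explicit expression in $A$, $B$ and $C$,
and the smoothing involves choices. The next theorem provides a metric which
involves none.

\begin{theorem}\label{th:canonical}
There is a real analytic potential $\psi$, canonically determined by
$(\D,v,\Sigma)$ and hence invariant, such that $\ddb\psi$ is a K\"ahler metric on $M$.
\end{theorem}

An {\bf automorphic form} of weight $2k$ is an invariant holomorphic function of
weight $2k$ on $\Sigma$. An autoequivalence which acts trivially on $M$ acts
by $\pm1$ on $\Lambda$, so $\Gamma$ acts on $\lambda^2$. Automorphic forms are
the invariant holomorphic sections of its powers.

\begin{theorem}\label{th:forms}
Let $F\subset M$ be a finite set of points in distinct $\Gamma$-orbits, and let $N\geq0$.
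For all sufficiently large $k$ the following holds. Given, at each $x\in F$,
an $N$-jet of a section of $\lambda^{2k}$ which is fixed by the stabilizer $\Gamma_x$,
there exists an automorphic form of weight $2k$ with these jets.
\end{theorem}

\begin{corollary}\label{co:projective}
Every compact subset of the normal complex space $\Gamma\backslash M$ has a
neighborhood which is embedded in a projective space by automorphic forms of a
single weight. In particular, every compact analytic subspace of
$\Gamma\backslash M$ is projective.
\end{corollary}

\begin{example}\rm\label{ex:elliptic}
Let $\D$ be the derived category of a complex elliptic curve, and let $v$ record rank
and degree. Then $M$ is the upper half plane, $\Gamma=PSL(2,\Z)$, and every nonzero
class is semistable \cite{Br07}. Normalize $Z$ so that $Z(\Lambda)=\Z+\Z\zeta$.
The numbers $m_1$ and $m_2$ are the successive minima of this lattice. Hence, on the
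usual fundamental domain,
$$
A=\tfrac12\log\left(1+|\zeta|^{-2}\right),\qquad B=-\tfrac12\log|\zeta|,\qquad
C=-\tfrac12\log\im\zeta .
$$
So $C$ is a potential for the Poincar\'e metric. The automorphic forms are the
classical ones, with no condition at the cusp.
\end{example}

\begin{remark}\rm
The Weil--Petersson form of \cite{FKY} is built from the Euler pairing. It is defined
for Calabi--Yau categories, on a subset of $M$, and its positivity is not known in general.
We do not address that question. Our potentials use semistable objects instead of the
Euler pairing, although $C$ recovers the potential of \cite{FKY} in
Examples~\ref{ex:elliptic} and~\ref{ex:abelian}. We also do not prove that the metric of
Theorem~\ref{th:canonical} is complete, and we do not claim that $\Gamma\backslash M$ is
quasi-projective.
\end{remark}

The invariant metric available in general is Bridgeland's distance function
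\cite{Br07}, which is defined by a supremum. Woolf \cite{Wo} proved that it is complete.
On the other hand, Kikuta \cite{Ki} and Fan \cite{Fa24} showed, respectively, that it
need not be CAT(0) and that it need not be a length metric.
The function $m_1$ is the categorical systole of \cite{Fa22,Ha}. Haiden \cite{Ha} proved
properness of the group action on the conjectural stability spaces of symplectic tori.

The idea of building a K\"ahler metric out of the shortest objects has a precedent
in McMullen's metric on Teichm\"uller space \cite{Mc}, and the logarithmic term which
makes our metric complete follows Carlson and Griffiths \cite{CG}. The new difficulty
is that $S_\sigma$ jumps along walls, which may be dense. We deal with it
in Proposition~\ref{pr:freeze}, using the quadratic form of the deformation theorem due to
Bayer, Macr\`\i\ and Stellari \cite{BMS,Ba}.

\section{Mass Potentials}\label{se:potentials}

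In this section we prove the first two claims of Theorem~\ref{th:main}, together
with a lower bound for $\ddb A$. Our main tool is the following result; see
\cite[Proposition A.5]{BMS} and \cite[Theorem 1.2]{Ba}.

\begin{theorem}[Bayer--Macr\`\i--Stellari]\label{th:BMS}
Let $\sigma\in\Sigma$, and let $Q$ be a quadratic form on $\Lambda_\R$ which is
nonnegative on $S_\sigma$. Let $\mathcal W\subset\Hom(\Lambda,\C)$ be a convex set
containing $Z_\sigma$ such that $Q$ is negative definite on $\ker W$ for all
$W\in\mathcal W$. Then $\mathcal W$ has a unique continuous lift to $\Sigma$ through
$\sigma$, and $Q$ is nonnegative on $S_\tau$ for every $\tau$ in this lift.
\end{theorem}

We first deduce that $\Sigma$ has charts of uniform size.

\begin{lemma}\label{le:charts}
For every $\sigma=(Z,\cP)\in\Sigma$, the ball $\|W-Z\|_\sigma\leq 1/(4r)$ lifts to a
compact neighborhood of $\sigma$. For $\tau$ in this neighborhood, the norms
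$\|\cdot\|_\sigma$ and $\|\cdot\|_\tau$ agree up to a factor of $2\sqrt r$.
\end{lemma}

\begin{proof}
The closed convex hull of $\{\gamma/|Z(\gamma)| : \gamma\in S_\sigma\}$ is a symmetric
convex body in $\Lambda_\R$. By John's theorem, it lies between $\{q\leq 1/r\}$ and
$\{q\leq1\}$ for some positive definite quadratic form $q$. Thus $q\leq|Z|^2$ on
$S_\sigma$, and $|U|\leq\sqrt r\,\|U\|_\sigma\sqrt q$ on $\Lambda_\R$ for all $U$.

If $\|W-Z\|_\sigma\leq1/(2\sqrt r)$, then $|W-Z|\leq\sqrt q/2$, and so $|Z|^2-q$ is
negative definite on $\ker W$. By Theorem~\ref{th:BMS}, this ball lifts. If $\tau$
is the lift of $W$, then $\sqrt q\leq|Z|\leq|W|+\sqrt q/2$ on $S_\tau$. Hence
$\sqrt q\leq2|W|$ on $S_\tau$, which gives $\|U\|_\tau\leq2\sqrt r\,\|U\|_\sigma$.
If $\|W-Z\|_\sigma\leq1/(4r)$, it follows that $\|W-Z\|_\tau\leq1/(2\sqrt r)$.
The lift through $\tau$ of the segment from $W$ to $Z$ ends at $\sigma$, so we may
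exchange the roles of $\sigma$ and $\tau$.
\end{proof}

The next proposition is the key to controlling $C$. Its proof shows that, after a small
perturbation, the supremum can be computed locally as if $S_\sigma$ were constant.

\begin{prop}\label{pr:freeze}
Let $G\colon(\Lambda_\R)^n\to[0,\infty)$ be a nonzero polynomial which is a quadratic
form in each of its $n$ arguments, and define
$$
F_G(\sigma)=\sup_{\gamma_1,\dots,\gamma_n\in S_\sigma}
\frac{G(\gamma_1,\dots,\gamma_n)}{\prod_j|Z_\sigma(\gamma_j)|^2}.
$$
Then $\log F_G$ is continuous and plurisubharmonic on $\Sigma$.
\end{prop}

\begin{proof}
The zero set of a semidefinite form is a subspace, and $S_\sigma$ spans
$\Lambda_\R$. Hence $F_G>0$. Fix a Euclidean norm $|\cdot|$ on $\Lambda_\R$, and use the
same symbol for the operator norm on $\Hom(\Lambda,\C)$. Given $\epsilon>0$, let
$G_\epsilon(x_1,\dots,x_n)=G(x_1,\dots,x_n)+\epsilon\prod_j|x_j|^2$.

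Fix $\sigma=(Z,\cP)$, and choose $c>0$ so that $|Z(\gamma)|\geq2c|\gamma|$ on
$S_\sigma$. Apply Theorem~\ref{th:BMS} to the form $|Z(x)|^2-4c^2|x|^2$.
For $0<\eta\leq c$, the ball $|W-Z|\leq\eta$ lifts to a neighborhood $N_\eta$ of $\sigma$, and
\begin{equation}\label{eq:uniform}
|W(\gamma)|\geq c|\gamma|\quad\text{whenever } |W-Z|\leq c,\ \tau\in N_c,
\text{ and }\gamma\in S_\tau .
\end{equation}
For such $W$ and $\tau$, the numbers
$$
K(W,\tau)=\sup_{\gamma_1,\dots,\gamma_n\in S_\tau}
\frac{G_\epsilon(\gamma_1,\dots,\gamma_n)}{\prod_j|W(\gamma_j)|^2}
$$
are therefore bounded by a constant $K_0$. Choose $\eta\leq c$ so that
$4\eta^2K_0(|Z|+c)^{2n-2}<\epsilon$. We claim that, if $|W-Z|\leq\eta$, then $K(W,\tau)$ does not
depend on $\tau\in N_\eta$.

Let $\tau,\tau'\in N_\eta$. The inequality
\begin{equation}\label{eq:multi}
G_\epsilon(\gamma_1,\dots,\gamma_n)\leq K(W,\tau)\prod_j|W(\gamma_j)|^2
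\end{equation}
holds on $S_\tau^n$. Assume that it holds on $S_{\tau'}^{i-1}\times S_\tau^{n-i+1}$.
Fix $\gamma_j\in S_{\tau'}$ for $j<i$ and $\gamma_j\in S_\tau$ for $j>i$. The quadratic form
$$
Q(x)=K(W,\tau)\,|W(x)|^2\prod_{j\neq i}|W(\gamma_j)|^2
-G_\epsilon(\gamma_1,\dots,\gamma_{i-1},x,\gamma_{i+1},\dots,\gamma_n)
$$
is nonnegative on $S_\tau$. If $|W'-Z|\leq\eta$ and $0\neq x\in\ker W'$, then
$|W(x)|\leq2\eta|x|$, and so
$$
Q(x)\leq\left(4\eta^2K_0(|Z|+c)^{2n-2}-\epsilon\right)|x|^2\prod_{j\neq i}|\gamma_j|^2<0 .
$$
By Theorem~\ref{th:BMS}, applied at $\tau$, the form $Q$ is nonnegative on $S_{\tau'}$.
Thus \eqref{eq:multi} holds on $S_{\tau'}^{i}\times S_\tau^{n-i}$. After $n$ steps we obtain
$K(W,\tau')\leq K(W,\tau)$, and the claim follows by symmetry.

Consequently, $F_{G_\epsilon}(\tau)=K(Z_\tau,\tau)=K(Z_\tau,\sigma)$ for all
$\tau\in N_\eta$. By \eqref{eq:uniform}, this expresses $\log F_{G_\epsilon}$ near
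$\sigma$ as the supremum of an equicontinuous family of pluriharmonic functions.
Since $\sigma$ was arbitrary, $\log F_{G_\epsilon}$ is continuous and plurisubharmonic on
all of $\Sigma$. Finally, $0\leq F_{G_\epsilon}-F_G\leq\epsilon c^{-2n}$ on $N_c$. So $F_G$ is
continuous, and $\log F_{G_\epsilon}\to\log F_G$ locally uniformly as $\epsilon\to0$.
\end{proof}

Taking $G=\det^2$, we see that $C$ is continuous and plurisubharmonic. Taking
$G=|U|^2$, we see that the norm $\|\cdot\|_\sigma$ depends continuously on $\sigma$.

We now turn to $A$ and $B$. A {\bf minimal system} for $\sigma$ is a sequence of semistable
objects $E_1,\dots,E_r$ such that $E_j$ has the least mass among the semistable objects whose
class is not in the span of $v(E_1),\dots,v(E_{j-1})$. Minimal systems exist, and
$|Z(E_j)|=m_j(\sigma)$. The first claim below is a case of the openness of stability
(cf.\ \cite[Section 9]{Br08}); we include the argument.

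\begin{lemma}\label{le:minimal}
The objects of a minimal system for $\sigma$ are $\tau$-semistable for all $\tau$
near $\sigma$. Moreover, each $m_j$ is continuous.
\end{lemma}

\begin{proof}
Suppose that the slicings of $\sigma$ and $\tau$ are at distance less than
$\epsilon<1/4$. Let $E$ be semistable of phase $\phi$ for one of them, and let $W$ be the
central charge of the other. The Harder--Narasimhan factors $E'$ of $E$ for the other have
phases in $(\phi-\epsilon,\phi+\epsilon)$. Projecting onto the ray of phase $\phi$ gives
\begin{equation}\label{eq:HN}
\sum_{E'}|W(E')|\leq|W(E)|/\cos(\pi\epsilon).
\end{equation}
Also, by Lemma~\ref{le:charts}, $Z_\tau/Z_\sigma\to1$ uniformly on $S_\sigma\cup S_\tau$ as
$\tau\to\sigma$.

Let $\phi$ be the $\sigma$-phase of $E_j$, and let $E'$ be one of its $\tau$-factors.
For $\tau$ near $\sigma$, two applications of \eqref{eq:HN} show that the $\sigma$-factors
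of $E'$ have $\sigma$-mass at most $2m_j(\sigma)$. Their phases are within $2\epsilon$ of $\phi$.
Only finitely many classes in $S_\sigma$ satisfy this mass bound, so for small $\epsilon$
these phases all equal $\phi$. Thus each $E'$ is $\sigma$-semistable of phase $\phi$.
If there were several such factors, each would have smaller $\sigma$-mass than $E_j$, and one of
them would have its class outside the span of $v(E_1),\dots,v(E_{j-1})$. This contradicts
minimality. Hence $E_j$ is $\tau$-semistable.

It follows that $\limsup_{\tau\to\sigma}m_j(\tau)\leq m_j(\sigma)$. Conversely, the class
of a $\tau$-semistable object is the sum of the classes of its $\sigma$-factors. So
\eqref{eq:HN} gives $m_j(\sigma)\leq\liminf_{\tau\to\sigma}m_j(\tau)$.
\end{proof}

In particular, $A$, $B$ and $C$ are potentials. Note that $\C$ acts freely and properly on
$\Sigma$, since $\re t=B(\sigma)-B(t\cdot\sigma)$ and $|\im t|/\pi$ is the distance between the
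slicings of $\sigma$ and $t\cdot\sigma$. The tangent space of $M$ at the image of $\sigma$ is
$\Hom(\Lambda,\C)/\C Z$, and we give it the quotient norm
$$
\|\xi\|=\min\left\{\|U\|_\sigma : U\text{ represents }\xi\right\}.
$$
This norm is continuous and invariant. Using local holomorphic sections of $\Sigma\to M$, we
regard potentials locally as functions on $M$, up to pluriharmonic terms. If $u$ is smooth, let
$L_u(\xi)=\sum u_{j\bar k}\xi_j\bar\xi_k$ denote its Levi form.

Clearly $A\geq B$. Also $C\geq B$, because a nonzero determinant of lattice vectors has absolute
value at least $1$. Define continuous invariant functions on $M$ and $TM$ by
\begin{equation}\label{eq:rho}
\rho=A+C-2B\geq0\qquad\text{and}\qquad h(\xi)=\frac{1}{2r}\,e^{-2r\rho}\,\|\xi\|^2 .
\end{equation}

\begin{prop}\label{pr:strict}
The potentials $A$ and $B$ are plurisubharmonic. Moreover, in any holomorphic chart on $M$ and for
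any constant vector field $\xi$, we have $\sum A_{j\bar k}\xi_j\bar\xi_k\geq h(\xi)$ as distributions.
\end{prop}

\begin{proof}
Let $E_1,\dots,E_r$ be a minimal system for $\sigma=(Z,\cP)$. By Lemma~\ref{le:minimal}, for
$\tau$ near $\sigma$ the number $m_j(\tau)$ is at most the $j$-th smallest of the $|Z_\tau(E_i)|$. Hence
$$
A(\tau)\geq a(\tau):=\frac12\log\sum_j|Z_\tau(E_j)|^{-2}\qquad\text{and}\qquad
B(\tau)\geq-\frac1r\sum_j\log|Z_\tau(E_j)|,
$$
with equality at $\sigma$. The right hand sides are plurisubharmonic. So $A$ and $B$ satisfy
the sub-mean value inequality on small discs centered at each point, which proves the first claim.

We next estimate $L_a$ at $\sigma$. Let $U$ represent $\xi$, and set
$$
u_j=\frac{U(E_j)}{Z(E_j)},\qquad p_j=m_j^{-2}e^{-2A},\qquad u_0=\sum_jp_ju_j .
$$
Then $\sum p_j=1$, and differentiating gives
$$
L_a(\xi)=\frac12\sum_jp_j|u_j-u_0|^2 .
$$
Since $-\log m_i\leq A$ for all $i$, we have $-\log m_j\geq rB-(r-1)A$. Therefore
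$p_j\geq e^{-2r(A-B)}$.

Given $\gamma\in S_\sigma$, write $\gamma=\sum c_jv(E_j)$. The determinant of the $v(E_j)$ is a
nonzero integer, so Cramer's rule and the definition of $C$ give
$$
|c_j|\leq e^{rC}|Z(\gamma)|\prod_{i\neq j}m_i=e^{r(C-B)}\frac{|Z(\gamma)|}{m_j}.
$$
Since $(U-u_0Z)(\gamma)=\sum c_j(u_j-u_0)Z(E_j)$, we conclude that
$$
\|\xi\|\leq\|U-u_0Z\|_\sigma\leq e^{r(C-B)}\sum_j|u_j-u_0|
\leq e^{r\rho}\sqrt{2r\,L_a(\xi)} .
$$
That is, $L_a\geq h$ at $\sigma$.

Now work in a chart, on an open set where $h(\xi)$ exceeds a constant $b$.
On each line $x+\zeta\xi$, the function $A-b|\zeta|^2$ is touched from below at every point by a
smooth function with positive Laplacian. So it is subharmonic. Since $h$ is continuous, the second
claim follows.
\end{proof}

Let $d$ be the length metric on $M$ defined by $\|\cdot\|$. It induces the topology of $M$,
and $\Gamma$ acts by isometries.

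\begin{lemma}\label{le:proper}
Closed $d$-balls in $M$ are compact, and $\Gamma$ acts properly discontinuously.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:charts}, a path in $\Sigma$ which starts at $\sigma$ and has length less than
$1/(8r\sqrt r)$ stays in a fixed compact neighborhood of $\sigma$. By the definition of the
quotient norm, a smooth path in $M$ has lifts of nearly the same length. Hence all closed
$d$-balls of some fixed radius are compact. So $d$ is complete, and the first claim follows from the
Hopf--Rinow theorem for length spaces.

Fix $x\in M$, a point $\sigma$ above it, and a minimal system $E_1,\dots,E_r$ for $\sigma$.
Choose $\eta>0$ so that the ball of radius $3\eta$ about $x$ lies in the image of the
set $N_c$ of \eqref{eq:uniform}, and so that $\varpi$ is injective on this ball.
Suppose that $\Phi\in\Aut$ induces $g\in\Gamma$ with $d(gx,x)<\eta$. Then
$\Phi\sigma=t\cdot\tau$ with $\tau\in N_c$, and $\re t=B(\tau)-B(\sigma)$ is bounded.
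Thus the objects $\Phi(E_j)$ are $\tau$-semistable of bounded mass. By \eqref{eq:uniform}, their
classes lie in a finite set. So there are only finitely many possibilities for the action of $\Phi$
on $\Lambda$.

If two such elements $g$ and $g'$ come from the same automorphism of $\Lambda$, then
$\varpi\circ g^{-1}g'=\varpi$, and $g^{-1}g'$ moves $x$ by less than $2\eta$. So $g^{-1}g'$ fixes the
ball of radius $\eta$ pointwise, and $g=g'$ because $M$ is connected. Hence only finitely many
$g$ satisfy $d(gx,x)<\eta$. Every ball is covered by finitely many balls of radius $\eta/2$,
so only finitely many $g$ satisfy $d(gx,x)\leq R$, for any $R$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{se:complete}

The first two claims follow from Lemma~\ref{le:proper} and Propositions~\ref{pr:freeze}
and~\ref{pr:strict}. It remains to construct $\varphi$. The lower bound $h$ degenerates only
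where $\rho$ is large, so we will place that region far away.

Consider the invariant potentials
$$
u_1=\tfrac12A+\tfrac12C\qquad\text{and}\qquad u_2=\tfrac14A+\tfrac14C+\tfrac12B;
$$
note that $u_1-u_2=\rho/4$. By Lemma~\ref{le:smoothing} below, there are smooth invariant potentials
$\widetilde u_1$ and $\widetilde u_2$ such that $u_j\leq\widetilde u_j\leq u_j+1$ and
$L_{\widetilde u_j}\geq h/8$. Then
$$
s=3+\widetilde u_1-\widetilde u_2\geq2+\rho/4
$$
is a smooth invariant function on $M$, and
$$
\varphi=\widetilde u_1-\log s
$$
is a smooth invariant potential. Its Levi form is
\begin{equation}\label{eq:levi}
L_\varphi=\left(1-\frac1s\right)L_{\widetilde u_1}+\frac1s\,L_{\widetilde u_2}
+\frac{|\partial s|^2}{s^2}\ \geq\ \frac h8+|\partial\log s|^2 .
\end{equation}
Hence $\ddb\varphi$ is a K\"ahler metric.

Consider a path $[0,1)\to M$ of finite length for this metric. By the last term of
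\eqref{eq:levi}, $\log s$ is bounded along the path, and therefore so is $\rho$. By the other term and
\eqref{eq:rho}, the path has finite length for $\|\cdot\|$. By Lemma~\ref{le:proper}, it stays in a
compact set. So the metric is complete, which proves Theorem~\ref{th:main}.

\begin{remark}\rm
The manifold $\Sigma$ itself also has a complete invariant K\"ahler metric. Choose $f$ with
$f'(y)=3+\arctan y$. The Levi form of $f(\varphi)$ on $\Sigma$ is at least
$L_\varphi+|\partial\varphi|^2/(1+\varphi^2)$, and $\partial\varphi$ restricts to $-dt/2$ on each $\C$-orbit.
Along a path of finite length, the image in $M$ has finite length and $\varphi$ is bounded. Hence the
integral of $|\partial\varphi|$ is finite, and the path converges.
\end{remark}

We used the following equivariant form of Richberg's theorem \cite{Ri}. The proof follows
\cite[Chapter I, \S5.E]{De}.

\begin{lemma}\label{le:smoothing}
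Let $u$ be a convex combination of $A$, $B$ and $C$ in which $A$ has coefficient at least $1/4$.
Then there exists a smooth invariant potential $\widetilde u$ such that
$u\leq\widetilde u\leq u+1$ and $L_{\widetilde u}\geq h/8$.
\end{lemma}

\begin{proof}
Since $\Gamma$ acts properly discontinuously, we can choose open sets $V_i'\Subset V_i$, each
relatively compact in a chart, so that the sets $gV_i'$ cover $M$ and the family
$\{gV_i\}_{(g,i)}$ is locally finite. Let $\chi_i\colon V_i\to[0,1]$ be smooth, compactly supported,
and equal to $1$ on $V_i'$.

Choose $0<\eta_i\leq1/5$ so that $6\eta_iL_{\chi_i}\geq-h/16$. By Propositions~\ref{pr:freeze}
and~\ref{pr:strict}, a sufficiently fine mollification $w_i$ of $u$ satisfies $L_{w_i}\geq3h/16$ and
$|w_i-u|<\eta_i$ on $V_i$. Let $w_i'=w_i+3\eta_i(2\chi_i-1)$. Then $L_{w_i'}\geq h/8$ and
$w_i'+\eta_i\leq u+1$ on $V_i$. Moreover,
\begin{equation}\label{eq:glue}
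w_i'-\eta_i>u\ \text{ on }V_i',\qquad\text{and}\qquad w_i'+\eta_i<u\ \text{ near }\partial V_i .
\end{equation}
Regard $w_i'$ as a potential over $V_i$, and transport it to $gV_i$ for each $g\in\Gamma$.

Recall the regularized maximum $\max_\eta(y_1,\dots,y_l)$ of \cite[Chapter I, Lemma 5.18]{De}.
It is smooth, convex, nondecreasing in each variable, and symmetric in the pairs $(y_j,\eta_j)$.
It commutes with adding a constant to all variables, and it lies between $\max y_j$ and $\max(y_j+\eta_j)$.
A variable $y_j$ can be dropped if $y_j+\eta_j\leq y_k-\eta_k$ for some $k$.
At each point, let $\widetilde u$ be the regularized maximum of the transported potentials which
are defined there, with parameters $\eta_i$. This is an invariant potential between $u$ and $u+1$, and it
is smooth by \eqref{eq:glue}. Its Levi form is at least a convex combination of the Levi forms
of its arguments, and hence at least $h/8$.
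\end{proof}

\section{Automorphic forms}\label{se:forms}

The goal of this section is to prove Theorems~\ref{th:canonical} and~\ref{th:forms}. Both follow from
one interpolation result, for which we need some notation.

Let $Z_1,\dots,Z_r$ be the values of the central charge on a basis of $\Lambda$. The form
$$
\Omega=\sum_j(-1)^{j-1}Z_j\,dZ_1\wedge\dots\wedge\widehat{dZ_j}\wedge\dots\wedge dZ_r
$$
is independent of the basis up to sign, and it identifies $\lambda^r$ with the canonical bundle of $M$.
So $\mu=e^{2rA}|\Omega|^2$ is an invariant measure on $M$ with positive continuous density.
Let $H_k$ be the Hilbert space of holomorphic functions $f$ of weight $k$ with
$$
\int_M|f|^2e^{-2kA}\,d\mu<\infty .
$$
The group $\Aut$ acts unitarily on $H_k$.

\begin{prop}\label{pr:interpolation}
Let $F\subset M$ be finite, and let $N\geq0$. For all sufficiently large $k$, there exist elements
of $H_k$ with arbitrarily prescribed $N$-jets on $F$ and with vanishing $N$-jets on $\Gamma F\smallsetminus F$.
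\end{prop}

We first explain how the remaining results follow from this proposition.

\begin{proof}[Proof of Theorem~\ref{th:canonical}]
Let $K_k=\sum_\nu|f_{k,\nu}|^2$, where $\{f_{k,\nu}\}$ is an orthonormal basis of $H_k$. This function on
$\Sigma$ does not depend on the basis. By the sub-mean value inequality, on each compact set we have
$K_k\leq b^{k+1}$ for some constant $b$. Hence
$$
K=\sum_{k\geq1}\frac{K_k}{k!}
$$
is a locally bounded sum of squared moduli of holomorphic functions, and so it is real analytic.
By Proposition~\ref{pr:interpolation}, it is positive everywhere.
Since $K_k(t\cdot\sigma)=e^{-2k\re t}K_k(\sigma)$, the function $K(t\cdot\sigma)$ depends only on
$\re t$, and it decreases from $\infty$ to $0$ with negative derivative. Define $\psi(\sigma)\in\R$ by
$$
K\left(\psi(\sigma)\cdot\sigma\right)=1 .
$$
Then $\psi$ is a real analytic potential, and we made no choices in defining it.

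The functions $\psi$ and $K-1$ are defining functions for the same real hypersurface in $\Sigma$, and
they have the same sign. So their Levi forms agree up to a positive factor on its complex tangent
spaces. These spaces project isomorphically onto the tangent spaces of $M$. Given a nonzero complex
tangent vector $U$, Proposition~\ref{pr:interpolation} with $N=1$ provides $k$ and $f\in H_k$ with
$df(U)\neq0$. Therefore
$$
L_K(U)=\sum_{k,\nu}\frac{|df_{k,\nu}(U)|^2}{k!}>0,
$$
and $\ddb\psi$ is a K\"ahler metric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:forms}]
We use Poincar\'e series. Let $J_x$ be the given jet at $x\in F$. By Proposition~\ref{pr:interpolation},
for large $k$ we can choose $f\in H_k$ which is nonzero on $F$. We can then choose $f'\in H_k$ so that
$ff'$ has $N$-jet $J_x/|\Gamma_x|$ at each $x\in F$, and has vanishing $N$-jet on
$\Gamma F\smallsetminus F$.

By the Cauchy--Schwarz inequality, $|ff'|e^{-2kA}$ is integrable for $\mu$. Since $\Gamma$ acts
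properly discontinuously and preserves $A$ and $\mu$, the series $\sum_{g\in\Gamma}g^*(ff')$ converges
absolutely in $L^1$ on each compact set. Its terms are holomorphic, so it converges locally uniformly,
with all derivatives, to an automorphic form of weight $2k$. Only the terms with $g\in\Gamma_x$
contribute to its $N$-jet at $x\in F$, and they sum to $J_x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:projective}]
Given $x\in M$, choose coordinates in which the finite group $\Gamma_x$ acts linearly. Let
$P_1,\dots,P_l$ be homogeneous generators of its ring of invariants. They embed $\Gamma\backslash M$
near the image of $x$. If $|\Gamma_x|$ divides $k$, then $\lambda^{2k}$ has an invariant frame $e$ near $x$.
For large such $k$, Theorem~\ref{th:forms} gives automorphic forms $f_0,\dots,f_l$ with the same $N$-jets as
$e,P_1e,\dots,P_le$, where $N=\max\deg P_j$. Then $f_j/f_0$ agrees with $P_j$ modulo the square of the
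maximal ideal of the quotient. So these ratios also embed a neighborhood.

Similarly, given two distinct orbits, there are two forms of equal weight whose ratio is defined at both
and separates them. Finitely many of these systems suffice for the points, and pairs of points, of a
compact neighborhood of the given set. Choose a common multiple of their weights, and take all
monomials of that weight in each system. The resulting map is the required embedding.
The last claim follows from Chow's theorem.
\end{proof}

We now turn to Proposition~\ref{pr:interpolation}. Here completeness is essential, since it allows us to
use the following form of the $L^2$ existence theorem \cite[Th\'eor\`eme 5.1]{De82}.

\begin{theorem}[Demailly]\label{th:L2}
Let $(X,\omega)$ be a K\"ahler manifold of dimension $n$ which admits some complete K\"ahler metric.
Let $\mathcal L$ be a holomorphic line bundle with a possibly singular Hermitian metric whose curvature
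current is at least $\omega$. Then every square integrable $\bar\partial$-closed $\mathcal L$-valued
$(n,1)$-form is $\bar\partial$ of a square integrable $\mathcal L$-valued $(n,0)$-form.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{pr:interpolation}]
Let $\widetilde A$ be the smoothing of $A$ given by Lemma~\ref{le:smoothing}, and let
$\omega=\ddb\widetilde A$. Choose a compactly supported function $\theta_0\leq0$ on $M$ which is smooth
away from $F$ and equals $\log|z|^2$ near each point of $F$, in coordinates centered at that point.
The sum $\theta=\sum_{g\in\Gamma}g^*\theta_0$ is locally finite and invariant, and its support has compact
image in $\Gamma\backslash M$. Hence $\ddb\theta\geq-b\,\omega$ for some constant $b$. For large $k$, the metric
on $\lambda^{k-r}$ with weight
$$
\exp\left(-2(k-r)\widetilde A-(r+N)\theta\right)
$$
therefore has curvature at least $\omega$.

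Let $f_0$ be a smooth compactly supported section of $\lambda^k$ which is holomorphic near $F$, has the
prescribed jets there, and vanishes near $\Gamma F\smallsetminus F$. Using $\Omega$, regard it as an
$(r-1,0)$-form with values in $\lambda^{k-r}$. The form $\bar\partial f_0$ is square integrable, because
its support is compact and avoids the poles of $\theta$. By Theorem~\ref{th:main}, $M$ admits a complete
K\"ahler metric. So Theorem~\ref{th:L2} gives a square integrable $f_1$ with
$\bar\partial f_1=\bar\partial f_0$.

Near each point of $\Gamma F$, the section $f_1$ is holomorphic and $|f_1|^2|z|^{-2(r+N)}$ is integrable.
Hence its $N$-jet vanishes there. Since $\theta\leq0$ and $|\widetilde A-A|\leq1$, the holomorphic section
$f_0-f_1$ lies in $H_k$. It has the required jets.
\end{proof}

\section{Examples}\label{se:examples}

We end with two examples. The first explains why we need more than one potential, and the second
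compares $C$ with the Weil--Petersson potential.

\begin{example}\rm\label{ex:points}
Let $\D$ be the derived category of two points, with $\Lambda=\Z^2$. The masses and phases of the two simple
objects can be chosen freely. So $M=\C$, and we may normalize $Z=(1,e^\zeta)$. Every semistable object is a
direct sum of shifts of the simple objects, and its mass is the sum of their masses. Therefore
$$
A=\tfrac12\log\left(1+e^{-2\re\zeta}\right)\qquad\text{and}\qquad B=C=-\tfrac12\re\zeta .
$$
Here $\ddb B=\ddb C=0$, so strict positivity comes from $A$ alone. On the other hand, $\ddb A$ is the pullback
of a round metric under $\zeta\mapsto e^\zeta$. It is incomplete, because the ends $\re\zeta\to\pm\infty$ are at finite
distance. These are exactly the directions in which $\rho\to\infty$. Since $M=\C$, this example also shows that
we cannot ask for a metric with curvature bounded above by a negative constant.
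\end{example}

\begin{example}\rm\label{ex:abelian}
Let $\D$ be the derived category of a complex abelian surface, and let $\Lambda$ be its numerical Grothendieck
group. The Mukai pairing on $\Lambda$ has signature $(2,r-2)$. Write $Z=(\alpha,\cdot)$ with $\alpha\in\Lambda_\C$.
On the component $\Sigma$ described in \cite[Section 15]{Br08}, the kernel of $Z$ is negative definite and
semistable classes satisfy $(\gamma,\gamma)\geq0$. Simple semihomogeneous bundles are stable \cite{FLZ}, and the
lines spanned by their classes are dense among the isotropic lines. Hence the sets
$$
\left\{\gamma/|Z(\gamma)| : \gamma\in S_\sigma\right\}\qquad\text{and}\qquad
\left\{x\in\Lambda_\R : (x,x)\geq0,\ |Z(x)|=1\right\}
$$
have the same closed convex hull. Since the determinant is multilinear, $C$ depends only on the orbit of $\alpha$
under the real orthogonal group. On the locus $(\alpha,\alpha)=0$, which is the expected stringy K\"ahler moduli
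space, this orbit is determined by $(\alpha,\bar\alpha)$. By homogeneity,
$$
C=-\tfrac12\log(\alpha,\bar\alpha)+\text{constant}
$$
on this locus. Up to normalization, this is the Weil--Petersson potential of \cite{FKY}.
\end{example}

\end{document}
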